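\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Stochastic vertex models with U-turn boundary\\ and the spectral gap of the open ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of the spectral gap of the asymmetric simple exclusion process on $N$ sites with two open boundaries, for every asymmetry $q\in[0,1)$ and all boundary rates $\alpha,\beta>0$, $\gamma,\delta\geq0$. This proves the dynamical phase diagram predicted by de Gier and Essler, including the exact constant in front of $N^{-3/2}$ in the maximal current phase. The proof uses functional relations for a stochastic vertex model with U-turn boundary.
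\end{abstract}

\section{Introduction}

Stochastic vertex models bring the Yang-Baxter equation to bear on interacting particle systems (e.g. \cite{BCG,BW,GS}). For systems with a boundary, the reflection equation \cite{Skl} plays the same role (e.g. \cite{CRV,He}). Zhong \cite{Zh} introduced colored stochastic vertex models with U-turn boundary and related their partition functions to the affine Hecke algebra of type $\tilde C_n$. If one keeps a single pair of opposite colors and places a U-turn at both ends, one obtains a transfer matrix that commutes with the generator of the open asymmetric simple exclusion process (open ASEP).

The open ASEP is the standard model of transport between two reservoirs. Its stationary measure has a low density, a high density and a maximal current phase \cite{DEHP}. The first question about its dynamics is the rate of relaxation to this measure, that is, the spectral gap. De Gier and Essler \cite{dGE1,dGE2,dGE3} predicted the gap from Bethe equations, identifying the relevant roots numerically. They found dynamical transitions inside the low and high density phases, which are seen neither by the stationary measure nor by domain wall theory \cite{DS}; see also \cite{PBE}. For the totally asymmetric process (TASEP) in the maximal current phase they found a gap of about $3.578\,N^{-3/2}$. Godreau and Prolhac \cite{GP1,GP2} later gave exact expressions for this constant and for its analogues on the phase boundary.

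Rigorous work has mainly concerned mixing times \cite{ES,FS,GNS,Sch,SS}, which give bounds on the gap but not its value. Part of the spectrum is explicit on special parameter manifolds where shocks perform random walks \cite{KJS}. To our knowledge, the predicted asymptotics have not been proved in any open region of parameters, even for the TASEP.

In this paper, we prove them in all phases and for every $q\in[0,1)$. The main results are Theorems \ref{ThmLD} and \ref{ThmMC}, which show the following.
\begin{itemize}
\item In the low and high density phases, the gap converges to a positive limit given by one of four explicit formulas. Away from the transition curves we also find the term of order $N^{-2}$.
\item On the coexistence line, with reservoir densities $\rho<1/2$ and $1-\rho$, the gap is asymptotic to $\pi^2(1-q)\rho(1-\rho)(1-2\rho)^{-1}N^{-2}$.
\item In the maximal current phase, on its boundary and at the triple point, the gap is asymptotic to $(1-q)N^{-3/2}$ times one of three explicit constants.
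\end{itemize}

The predictions are due to the authors cited above, and the functional relations that we use are also known in physics \cite{CYSW,CN,dGE1,LP}. What is new is a proof of which solution describes the gap, together with its asymptotic analysis. Monotonicity of the process makes the gap a simple eigenvalue, so it can be followed as the parameters vary. We identify its solution for the TASEP at every $N$, and then show that the solution cannot leave a small region when the other parameters are turned on. The idea of following a Perron-Frobenius eigenvalue in this way goes back to Yang and Yang \cite{YY}; see also \cite{DGHMT}.

Section \ref{S2} describes the process and the vertex model. Section \ref{S3} derives functional relations for the slowest mode. Section \ref{S4} states and proves the results on the gap.

\section{The open ASEP and the vertex model with U-turn boundary}\label{S2}

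We define the process in Section \ref{S21}, the vertex weights in Section \ref{S22}, and the transfer matrix in Section \ref{S23}. Throughout, $N\geq2$.

\subsection{The model}\label{S21}

The open ASEP is a Markov process on $\{0,1\}^N$. Adjacent entries change by $10\to01$ at rate $1$ and by $01\to10$ at rate $q\in[0,1)$. At site $1$, particles enter at rate $\alpha>0$ and leave at rate $\gamma\geq0$. At site $N$, they leave at rate $\beta>0$ and enter at rate $\delta\geq0$. There are unique $a,b\geq0$ and $c,d\in(-1,0]$ with
\[
\alpha=\frac{1-q}{(1+a)(1+c)},\quad \gamma=-ac\,\alpha,\quad \beta=\frac{1-q}{(1+b)(1+d)},\quad \delta=-bd\,\beta .
\]
The reservoir densities are $1/(1+a)$ and $b/(1+b)$. Reflecting the segment and exchanging particles with holes swaps $(a,c)$ and $(b,d)$.

We write the generator, acting on measures, as $M=M_L+M_1+\dots+M_{N-1}+M_R$, where $M_i$ acts on sites $i,i+1$. The spectral gap is
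\[
\lambda_N:=\min\{-\re\mu:\ \mu\neq0\text{ is an eigenvalue of }M\}>0 .
\]

\begin{proposition}\label{Simple}
The number $-\lambda_N$ is an algebraically simple eigenvalue of $M$.
\end{proposition}

\begin{proof}
In the space of real functions modulo constants, the increasing functions form a closed pointed cone. Its interior consists of the functions that increase strictly whenever a particle is added. A linear map that sends every nonzero element of such a cone to the interior has its spectral radius as an algebraically simple eigenvalue, and all its other eigenvalues have smaller modulus \cite{Van}. It suffices to check this hypothesis for the Markov semigroup at all positive times.

Under the basic coupling, two configurations that differ at one site remain ordered, and differ at one site until they merge. Mark this site by $*$. The moves $10\to01$, $1{*}\to{*}1$, ${*}0\to0{*}$, entry at an empty site $1$, and exit of a particle at site $N$ all have positive rate.

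From any marked state we can empty the sites to the right of $*$, move $*$ to site $N$, and fill the other sites. Moving $*$ back gives ${*}1^{N-1}$. From there we can reach ${*}0^{j-1}\tau$ for any word $\tau$ of length $N-j$, move $*$ to site $j$, and create any word on its left. So any marked state leads to any other. Hence the semigroup sends each nonconstant increasing function to the interior of the cone.
\end{proof}

\subsection{The $R$ vertices and the cap vertices}\label{S22}

The weights of the $R$ vertex and of the two cap vertices are the matrices
\[
R_i(z)=I+\frac{1-z}{1-qz}M_i,\quad K(z)=I+\frac{1-z^2}{(1+az)(1+cz)}\frac{M_L}{\alpha},\quad \overline K(z)=I+\frac{1-z^2}{(1+bz)(1+dz)}\frac{M_R}{\beta}.
\]
These are the $\Gamma-\Gamma$ and cap weights of \cite{Zh} on the colors $1,\overline1$. For $K$, the parameters there are $\nu=1/a$ and $t=-ac$. Each of the three matrices is inverted by $z\mapsto1/z$. They satisfy the Yang-Baxter equation and the reflection equation
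\begin{align*}
R_i(z)R_{i+1}(zz')R_i(z')&=R_{i+1}(z')R_i(zz')R_{i+1}(z),\\
R_1(z/z')K(z)R_1(zz')K(z')&=K(z')R_1(zz')K(z)R_1(z/z'),
\end{align*}
and the second also holds for $R_{N-1},\overline K$.

To close the U-turn on the right we use the following matrix, with rows and columns indexed by $0,1$:
\[
\widetilde K(z)=\frac{(1-qz^2)\,\widehat K(z)}{(1-q^2z^2)(1+bz)(1+dz)},\qquad
\widehat K(z)=\begin{pmatrix}1+bd+q(b+d)z&1-q^2z^2\\ -bd(1-q^2z^2)/q&(b+d)z+q(1+bd)z^2\end{pmatrix}.
\]
Let it act on an auxiliary site $N+1$, and let $\Tr$ be the partial trace over that site. Multiplying out gives
\begin{equation}\label{dual}
\Tr\big(\widetilde K(z)R_N(z^2)\big)=\overline K(z).
\end{equation}

\subsection{The transfer matrix}\label{S23}

The transfer matrix is
\[
\mathsf t(z):=\Tr\big(\widetilde K(z)R_N(z)\cdots R_1(z)K(z)R_1(z)\cdots R_N(z)\big).
\]
By Sklyanin's theorem \cite{Skl}, the matrices $\mathsf t(z)$ commute with each other; see \cite{CRV} for this stochastic normalization. We set
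\[
h(x):=(1-ax)(1-bx)(1-cx)(1-dx),\qquad U(x):=\frac{(1+qx)^{2N}(1-q^2x^2)}{1-qx^2},\qquad \sigma:=qx+\frac1x .
\]
The next proposition collects known properties of $\mathsf t$ (cf. \cite{CYSW,CRV}). They are identities of rational functions, and part (d) extends $\mathsf t$ to $q=0$.

\begin{proposition}\label{Transfer}
The following hold.
\begin{itemize}
\item[(a)] $\mathsf t(\pm1)=I$ and $\mathsf t'(1)=-2M/(1-q)$.
\item[(b)] $\mathsf t(0)=(1+abcd\,q^{N-1})I$.
\item[(c)] $\mathsf t(z)\mathsf t(1/z)=I+O((z-1)^{2N+1})$.
\item[(d)] $x^{-N-2}U(x)h(x)\mathsf t(-x)$ is a polynomial in $\sigma$ of degree at most $N+2$, whose coefficients are polynomial in $q,a,b,c,d$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We have $K(\pm1)=I$ and $R_i(\pm1)^2=I$, and \eqref{dual} gives $\Tr\widetilde K(\pm1)=1$. For the derivative use \eqref{dual} again, noting that $R_N(z)^2$ and $R_N(z^2)$ agree to first order at $z=1$.

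(b) View $R_k(0)\cdots K(0)\cdots R_k(0)$ as a $2\times2$ matrix on site $k+1$. By induction on $k$, its $00$, $10$ and $01$ entries are $0$, $I$ and $-ac\,q^kI$. Now take the trace against $\widetilde K(0)$.

(c) Replace the factors $R_i(z)$ to the left of $K$ by $R_i(z\xi_i)$, and those to the right by $R_i(z/\xi_i)$. By \eqref{dual},
\[
\mathsf t(\xi_N)=\overline K(\xi_N)R_{N-1}(\xi_N\xi_{N-1})\cdots K(\xi_N)\cdots R_{N-1}(\xi_N/\xi_{N-1}),
\]
and $\mathsf t(1/\xi_N)$ is the product of the inverse factors in reverse order. By the Yang-Baxter equation, permuting the $\xi_i$ conjugates $\mathsf t(z)$ by a matrix independent of $z$. Thus $\mathsf t(z)\mathsf t(1/z)-I$ vanishes at the $2N$ points $\xi_i^{\pm1}$. It also vanishes at $z=1$. Now let all $\xi_i\to1$.

(d) Let $E_{ij}$ be the matrix units, and put
\[
X_1=zI,\quad X_2=\diag(z^2,1),\quad X_3=(1-z^2)E_{10},\quad X_4=(1-z^2)E_{01}.
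\]
Then $(1+az)(1+cz)K=(a+c)X_1+(1+ac)X_2+X_3-acX_4$. Put $u_0=(1-q)z$, $u_1=1-2qz+qz^2$, $u_2=1-2z+qz^2$ and $u_3=(1-z)(1-qz)$. The map $X\mapsto(1-qz)^2R(z)(X\otimes I)R(z)$ acts by
\begin{align*}
X_1&\mapsto\diag(u_1,qu_2)\otimes X_1+u_0\big(\diag(-q,1)\otimes X_2+E_{01}\otimes X_3+qE_{10}\otimes X_4\big),\\
X_2&\mapsto\diag(qu_2,u_1)\otimes X_2+u_0\big(\diag(1,-q)\otimes X_1+E_{01}\otimes X_3+qE_{10}\otimes X_4\big),\\
X_3&\mapsto u_3\big((1-q)E_{10}\otimes(X_1+X_2)+I\otimes X_3\big),\\
X_4&\mapsto u_3\big((1-q)E_{01}\otimes(X_1+X_2)+qI\otimes X_4\big).
\end{align*}
Each $u_i$ is a linear form in $z$ and $1+qz^2$, and each $\Tr(\widehat KX_j)$ is a quadratic form in them. Applying the map $N$ times proves the claim. The factor $1/q$ in $\widehat K$ cancels because every coefficient of $X_4$ above is divisible by $q$.
\end{proof}

\section{Functional relations for the slowest mode}\label{S3}

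By Propositions \ref{Simple} and \ref{Transfer}, the eigenvector of $M$ for $-\lambda_N$ is an eigenvector of $\mathsf t(-x)$. Call the eigenvalue $\Lambda(x)$, and put $g:=h\Lambda$. The function $g$ is real on the real axis, analytic in $|x|<1/q$, and continuous in the parameters. Moreover $x^{-N-2}Ug$ is a polynomial in $\sigma$ of degree at most $N+2$.

We call a function even if it is invariant under $x\mapsto1/x$. An even function vanishes to even order at $\pm1$. Hence
\begin{equation}\label{basic}
\begin{gathered}
g(0)=1+abcd\,q^{N-1},\qquad g(\pm1)=h(\pm1),\\
\Lambda(x)\Lambda(1/x)=1+O((1+x)^{2N+2}),\qquad \lambda_N=-\tfrac{1-q}2\Lambda'(-1).
\end{gathered}
\end{equation}
We write $(y)_\infty:=\prod_{k\geq0}(1-q^ky)$ and
\[
h^*(x):=x^4h(1/x),\quad H(x):=\prod_{k\geq0}h(q^kx),\quad S(x):=2+x+\frac1x,\quad J(x):=x(1-x^2)S(x)^N,
\]
\[
\eta(x):=\frac{J(x)}{J(qx)}=q^{N-1}\Big(\frac{1+x}{1+qx}\Big)^{2N}\frac{1-x^2}{1-q^2x^2}.
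\]
The function $\eta$ is exponentially small in $N$ on compact subsets of $|x|<q^{-1/2}$.

The first relation below is the Baxter form of the Bethe equations of \cite{dGE1}. Relation \eqref{YY} is a form of the Wronskian identity of \cite{LP}.

\begin{proposition}\label{PropQ}
There is a nonzero real polynomial in $\sigma$ of degree at most $N-1$, written $Q(x)$ as a function of $x$, such that
\begin{equation}\label{TQ}
g(x)Q(x)=h^*(x)Q(1/x)+h(qx)J(x)\,(Q/J)(qx).
\end{equation}
\end{proposition}

Since $Q/J$ is analytic at $0$, this also makes sense for $q=0$.

\begin{proposition}\label{PropY}
Assume that $q(1+2abcd\,q^{N-1})<1$, which holds for large $N$. There is a unique analytic function $Y$ on $|x|<1/q$ with $Y(0)=1$ and
\begin{equation}\label{defY}
Y(x)=g(x)Y(qx)-\eta(x)h(qx)h^*(qx)Y(q^2x).
\end{equation}
It is continuous in the parameters, and for some real constants $B,C$,
\begin{align}
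Y(x)Q(x)-h^*(x)Y(qx)Q(1/x)&=C\,J(x)H(qx),\label{YQ}\\
Y(x)Y(1/x)-h(x)h(1/x)Y(qx)Y(q/x)&=B\,S(x)^N(x^2)_\infty(x^{-2})_\infty .\label{YY}
\end{align}
\end{proposition}

We will recover the gap from zeros and boundary values. Let $\langle\cdot\rangle$ denote the mean over the unit circle. The following lemma is the Poisson-Jensen formula evaluated at $0$ and differentiated at $-1$.

\begin{lemma}\label{PJ}
Let $\psi$ be meromorphic near the closed unit disc and real on the real axis, with $\psi(-1)=1$. Put $L=\log|\psi|^2$ on the circle. Then
\[
\log|\psi(0)|=\sum_w\pm\log|w|+\tfrac12\langle L\rangle,\qquad -\psi'(-1)=\sum_w\pm\frac{1-w}{1+w}-\langle L/S\rangle,
\]
where the sums run over the zeros (sign $+$) and poles (sign $-$) in the open disc.
\end{lemma}

The rest of this section proves the two propositions. For $q>0$ put $f^\sharp(x):=(qx^2)^{N+2}f(1/(qx))$. Then
\begin{equation}\label{sharp}
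(Ug)^\sharp=Ug,\qquad (Uh)^\sharp=U\eta\,h^*(qx),\qquad (Uh^*)^\sharp=U\eta\,h(qx).
\end{equation}
Suppose that $f=f^\sharp$ is rational and that its only possible poles in $\mathbb C^*$ are simple poles at $\pm q^{-1/2}$. Then $x^{-N-2}f$ is a function of $\sigma$, so it has even order at these two points. It is therefore a polynomial in $\sigma$.

\begin{proof}[Proof of Proposition \ref{PropQ}]
We may assume $q>0$, since the case $q=0$ follows by normalizing $Q$ and taking a limit.

The function $Uh+(Uh)^\sharp$ agrees with $Ug$ at $0$ and $\pm1$. Hence
\begin{equation}\label{defD}
Ug-Uh-(Uh)^\sharp=x^N(1-x^2)(1-q^2x^2)D,\qquad D\in\mathcal P,
\end{equation}
where $\mathcal P$ is the space of polynomials in $\sigma$ of degree at most $N-1$. We have $D\neq0$ because $\Lambda'(-1)\neq0$.

Consider the $2N$-dimensional space of real germs at $x=-1$ modulo $(1+x)^{2N}$. It carries the nondegenerate form
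\[
(f_1,f_2):=-\operatorname*{Res}_{x=-1}\frac{f_1f_2\,d\sigma}{(\sigma+1+q)^{2N}}=\operatorname*{Res}_{x=-1}f_1f_2\,\frac{x^{N-1}(1-qx^2)}{(1+qx)^{2N}}\,\frac{dx}{xS^N}.
\]
The $N$-dimensional subspace $\mathcal P$ is orthogonal to itself. Let $\chi=x^{-2}h\sqrt\Lambda$, and let $\mathcal E$ be the $N$-dimensional space of germs $f$ for which $\chi f$ is even. By \eqref{defD},
\[
\frac{x^{N-1}(1-qx^2)}{(1+qx)^{2N}}D\equiv\chi\cdot\frac{\Lambda^{1/2}-\Lambda^{-1/2}}{x^{-1}-x}\pmod{(1+x)^{2N}} .
\]
The last fraction is even to this order, by \eqref{basic}. An even function times $dx/x$ has no residue at $-1$, so $D$ is orthogonal to $\mathcal E$. Thus $\mathcal P+\mathcal E$ is a proper subspace, and there is a nonzero $Q\in\mathcal P\cap\mathcal E$.

The odd part of $\chi Q$ vanishes to order $2N$ at $-1$, hence to order $2N+1$. Therefore $gQ-h^*Q(1/x)=O((1+x)^{2N+1})$. Multiply the difference of the two sides of \eqref{TQ} by $x^{-N-2}U$. By \eqref{sharp}, the result is a polynomial in $\sigma$ of degree at most $2N+1$. It has a zero of order $2N+1$ at $x=-1$ and a zero at $x=1$, so it vanishes.
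\end{proof}

\begin{proof}[Proof of Proposition \ref{PropY}]
By the Schwarz lemma, the right side of \eqref{defY} is a contraction on bounded analytic functions on a small disc with value $1$ at $0$. This gives $Y$ near $0$, continuously in the data, and \eqref{defY} extends it to $|x|<1/q$.

The left side of \eqref{YY} is even. By \eqref{basic} and \eqref{defY}, it vanishes to order $2N+2$ at $-1$ and to order $2$ at $1$. If $q=0$, then $Y=g$ is a polynomial of degree at most $N+2$. In that case \eqref{YY} follows by comparing degrees, and \eqref{YQ} is \eqref{TQ}. From now on let $q>0$.

By \eqref{TQ} and \eqref{defY}, both sides of \eqref{YQ} satisfy $Z(x)=\eta(x)h(qx)Z(qx)$. Their ratio is meromorphic at $0$ and invariant under $x\mapsto qx$, so it is constant.

For \eqref{YY}, put $P=Y/H$ and $\omega(x)=\eta(x)h^*(qx)/h(x)$. By \eqref{sharp}, equation \eqref{defY} at $x$ and at $1/(qx)$ reads
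\[
P(x)+\omega(x)P(q^2x)=\Lambda(x)P(qx),\qquad P(q/x)+\omega(x)P(1/(qx))=\Lambda(x)P(1/x).
\]
Eliminating $\Lambda$ shows that $W(x)=P(x)P(1/x)-P(qx)P(q/x)$ satisfies $W(x)=\omega(x)W(qx)$. So does $S^N(x^2)_\infty(x^{-2})_\infty/(H(x)H(1/x))$. Hence the left side of \eqref{YY}, divided by $S^N(x^2)_\infty(x^{-2})_\infty$, is an elliptic function on $\mathbb C^*/q^{\mathbb Z}$.

We have seen that this function has no pole at $\pm1$. At $x=\pm q^{-1/2}$ we have $g(x)=0$, since $U$ has a pole there, and $\eta(x)=-q^{-2}$. So \eqref{defY} gives $Y(x)=h(x)h(1/x)Y(q/x)$, and the left side of \eqref{YY} vanishes. The elliptic function therefore has no poles and is constant.
\end{proof}

\section{The spectral gap}\label{S4}

We first identify the slowest mode of the TASEP for every $N$. We then use it as the starting point for general parameters.

\subsection{The slowest mode for special parameters}

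In this subsection $q=c=d=0$. Put $s=x+1/x$ and $p_a(s)=1+a^2-as$. Then \eqref{YY} reads
\begin{equation}\label{tasep}
g(x)g(1/x)=p_a(s)p_b(s)+B(2+s)^{N+1}(2-s),
\end{equation}
which is equivalent to the Bethe equations of \cite{CN}. For $\im s>0$ define, with all arguments in $(0,\pi]$,
\[
\Theta(s):=(N+1)\arg(s+2)+\arg(s-2)-\arg(-p_a(s))-\arg(-p_b(s)).
\]
We call two zeros of $g$ a \emph{principal pair} in either of two cases: they are non-real conjugates and the one with $\im s>0$ has $\Theta(s)=0$; or they are real and both have $p_a(s)<0$, $p_b(s)<0$. In both cases
\begin{equation}\label{wedge}
(N+1)\,|\arg(s+2)|\leq2\pi .
\end{equation}

\begin{theorem}\label{ThmT}
For all $a,b\geq0$ we have $B>0$. The zeros of $g$ in the open unit disc are a principal pair, together with one more zero in $(0,1)$ when $(1-a)(1-b)<0$.
\end{theorem}

\begin{proof}
Suppose that $B=0$. Then $\Lambda(x)\Lambda(1/x)=1$, so up to sign $\Lambda$ is a product of some of the two factors $\frac{x-a}{1-ax}$, $\frac{x-b}{1-bx}$. Since $\Lambda(0)=1$, it is constant, which contradicts $\lambda_N>0$. Thus $B$ has the same sign for all $a,b$, and $g$ has degree $N+2$.

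Let $a=b\to\infty$. The limiting process is the closed TASEP, whose stationary measures are spanned by the states $0^{N-k}1^k$. To first order in $\alpha=\beta$, the index $k$ performs a reflecting walk on $\{0,\dots,N\}$ with rate $\alpha$ in each direction. So, by first order perturbation theory, $a\lambda_N\to2-2\cos\vartheta$, where $\vartheta=\pi/(N+1)$.

For $z\neq0$ we have $K\to I$ and $\widetilde K\to E_{11}$, so the limit of $\mathsf t(z)$ fixes each state $0^{N-k}1^k$. Hence $g/a^2\to x^2$. Thus $g$ has exactly two zeros $w_1,w_2$ in the disc, they tend to $0$, and $a^2w_1w_2\to1$. Evaluating \eqref{tasep} at the smaller one gives $B=O(a^{2-N})$. Lemma \ref{PJ} for $\Lambda$ now gives
\[
\lambda_N=\frac2{1+a}-\frac{w_1}{1+w_1}-\frac{w_2}{1+w_2}+O(a^{-2}).
\]
Therefore $aw_{1,2}\to e^{\pm i\vartheta}$, and $\Theta\to(N+2)\vartheta-(\pi+\vartheta)=0$. At a non-real zero, \eqref{tasep} shows that $\Theta$ is a multiple of $\pi$, which is even exactly when $B>0$. So $B>0$, and for large $a=b$ the pair is principal.

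Now vary $a,b$. The right side of \eqref{tasep} is positive on $[-2,2)$. On the interval $\{s\geq2:p_a(s)\geq0,\ p_b(s)\geq0\}$ it has negative derivative and exactly one root $s_0$. The other $N+1$ roots never meet this interval or $[-2,2]$. Hence exactly two of the corresponding zeros of $g$ lie in the disc for all $a,b$.

At a real root other than $s_0$, either $s<-2$ and $\Theta$ has boundary value $N\pi$, or $p_a,p_b<0$ and $\Theta$ has boundary value $0$. By continuity, the two zeros remain principal. Finally, $g(0)=1$ and $g(1)=(1-a)(1-b)$. So the zero corresponding to $s_0$ lies in $(0,1)$ exactly when $(1-a)(1-b)<0$.
\end{proof}

\subsection{Asymptotics of the spectral gap}

We now fix $q,a,b,c,d$ and let $N\to\infty$. By symmetry we may assume $a\geq b$. We read $1/(qa)$ as $+\infty$ when $q=0$.

\begin{theorem}\label{ThmLD}
Assume that $a>1$ and $a\geq b$. Let $\hat x\in(0,1)$ be the unique positive solution of
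\[
a\cdot\min\Big(x,\frac1{qa}\Big)\cdot x\cdot\max(x,b)=1,
\]
and let $\hat w_0,\hat w_1,\hat w_2,\hat w_3$ be the four factors on the left at $x=\hat x$. Then
\[
\lim_{N\to\infty}\lambda_N=\lambda_\infty:=(1-q)\Big(\sum_{i=0}^3\frac1{1+\hat w_i}-2\Big).
\]
If $\hat x\notin\{b,1/(qa)\}$, then with $j:=\mathbf 1_{\hat x>b}+\mathbf 1_{\hat x<1/(qa)}$,
\[
\lambda_N=\lambda_\infty+(1-q)\,\frac{j^2\pi^2\,\hat x}{1-\hat x^2}\,N^{-2}+O(N^{-3}).
\]
\end{theorem}

The theorem divides the low density phase into four regions:
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{|c|c|c|c|}
\hline
\text{Region}&\hat x&\lambda_\infty/(1-q)&j\\\hline
b>a^{-1/3},\ b>q^2a&(ab)^{-1/2}&\frac1{1+a}+\frac1{1+b}-\frac2{1+\sqrt{ab}}&1\\\hline
b<a^{-1/3},\ a<q^{-3/2}&a^{-1/3}&\frac{(a^{1/3}-1)^3}{1+a}&2\\\hline
\sqrt q<b<q^2a&q/b&\frac1{1+a}-\frac1{1+qa}+\frac1{1+b}-\frac q{q+b}&0\\\hline
b<\sqrt q,\ a>q^{-3/2}&\sqrt q&\frac1{1+a}-\frac1{1+qa}+\frac{1-\sqrt q}{1+\sqrt q}&1\\\hline
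\end{array}
\]
The limit is positive except on the coexistence line $a=b$, where $N^2\lambda_N\to(1-q)\pi^2a/(a^2-1)$.

\begin{theorem}\label{ThmMC}
Assume that $b\leq a\leq1$, and let $m:=1-\mathbf 1_{a=1}-\mathbf 1_{b=1}$. There is a unique pair $(v,\kappa)$ with $v\in\mathbb R$, $\re\kappa>0$ and $\im\kappa>0$ such that
\begin{equation}\label{limit}
\kappa^2+2m\log\kappa=-v+(m+1)\pi i,\qquad 8\pi\re\kappa=\int_{\mathbb R}\log\big(1+y^{2m}e^{v-y^2}\big)\,dy .
\end{equation}
We have $\lim_{N\to\infty}N^{3/2}\lambda_N=(1-q)C_m$, where
\[
C_m:=-\frac13\re\kappa^3-\frac1{8\pi}\int_{\mathbb R}y^2\log\big(1+y^{2m}e^{v-y^2}\big)\,dy .
\]
\end{theorem}

A rough numerical evaluation gives $C_1\approx3.58$, in agreement with \cite{dGE2}, and $C_0\approx2.8$, $C_{-1}\approx1.8$. Strict positivity of $C_m$ follows from the $O(N^{3/2})$ mixing time of the TASEP \cite{Sch,SS}, since $C_m$ does not depend on $q,c,d$.

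The remainder of the paper proves these two theorems.

\begin{proof}[Proof of Theorem \ref{ThmLD}]
Join $(q,a,b,c,d)=(0,2,2,0,0)$ to the given parameters by a straight segment. For a triple $w$ put
\[
G_w(x):=(x-a)(1-bx)(1-cx)(1-dx)\prod_{i=1}^3\frac{x-w_i}{1-w_ix},\qquad \hat g:=G_{(\hat w_1,\hat w_2,\hat w_3)}.
\]
The function $\hat g$ is analytic in $|x|<1/\hat x$ and continuous in the parameters. The equation for $\hat x$ and $a\geq b$ give $b\hat x\leq1$. Fix $r>1$ with $S(r)<4.4$ and $r<\min(1/\hat x,q^{-1/2})$ along the segment. Let $\|\cdot\|$ be the supremum norm on $|x|<r$. Choose $\epsilon>0$ so small that the following hold along the segment.
\begin{itemize}
\item[(i)] Let $f$ be analytic and real on the real axis, with $\|f-\hat g\|\leq\epsilon$. Then $f$ has two or three zeros $w_i$ in the closed unit disc, so close to the $\hat w_i$ that
\[
\re w_i>0,\qquad |w_1|,|w_2|<\min\Big(\frac1r,\frac1{qb}\Big),\qquad q^2a|w_1|<1,\qquad |w_3|>qb .
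\]
The non-real ones have modulus less than $1/r$.
\item[(ii)] At each of the finitely many points of the segment with $ab^3=1$ or $q^3a^2=1$, the triple $w=(a^{-1/3},a^{-1/3},a^{-1/3})$ satisfies either $G_w=\hat g$ or $\|G_w-\hat g\|>\epsilon$.
\end{itemize}
For $x$ in the lower half of the unit disc, define, with arguments in $[0,\pi)$,
\[
\theta(x):=N\arg S(x)+\arg(1-qax)-\arg(b-x).
\]
For given $N$, call a point of the segment \emph{good} if $\|g-\hat g\|<\epsilon$ and $\theta<3\pi/2$ at every zero of $g$ in the lower half disc. Call it \emph{weakly good} if the non-strict inequalities hold. Limits of good points are weakly good. The good points form an open set, because $\theta\geq3\pi/2$ forces $N\arg S\geq\pi/2$ and so keeps a zero away from the real axis.

\medskip\noindent\emph{Step 1: the starting point is good for large $N$.}
By Theorem \ref{ThmT} and Lemma \ref{PJ}, the principal pair satisfies $4w_1w_2=e^{-\langle L\rangle/2}$, where $L=\log|\Lambda|^2\geq0$. So one of the two zeros has modulus at most $1/2$. By \eqref{wedge}, it has $|s+2|\geq9/2-o(1)$. Evaluating \eqref{tasep} there gives $B=O(4.4^{-N})$. Thus $L$ and $4w_1w_2-1$ are exponentially small.

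If the pair is real, both zeros are below $1/2$. If it is not, their arguments are $O(1/N)$. In both cases $w_1,w_2\to1/2$. The Poisson-Jensen formula gives $g\to\hat g$ inside the unit disc, and \eqref{tasep} transfers this to $|x|=r$.

At a zero in the lower half disc we have $\theta\leq N\arg S\leq2\arg(s-5/2)$. If its imaginary part has modulus at least $N^{-2}$, then $\arg(s-5/2)=\pi/2+o(1)$. Otherwise $N\arg S=o(1)$. Hence $\theta\leq\pi+o(1)$.

\medskip
In Steps 2--4 we take any sequence of weakly good points with $N\to\infty$, and show that
\begin{equation}\label{claim}
\|g-\hat g\|\to0,\qquad \theta\leq\pi+o(1)\ \text{ at the zeros of $g$ in the lower half disc}.
\end{equation}
It follows that for large $N$ there is no first point of the segment that fails to be good. The endpoint is then good, and \eqref{claim} applies to it.

We pass to subsequences freely, and in limiting formulas the parameters denote their limits. We may assume $g\to g_\infty$ on compact subsets of $|x|<r$. By the construction of $Y$, we then have $Y\to Y_\infty:=\prod_{k\geq0}g_\infty(q^kx)$. The bound on $\theta$ gives $N|\arg S|\leq5\pi/2$ at the zeros of $g$ in the unit disc. So the zeros of $g_\infty$ in the closed unit disc are positive numbers $w_1\leq w_2$, and possibly $w_3\geq w_2$.

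\medskip\noindent\emph{Step 2: the inner region.}
Normalize $Q$ by $\max_{|x|=1}|Q|=1$. Since $Q(1/x)=Q(x/q)$, we have $|Q|\leq1$ on $1\leq|x|\leq1/q$. Let $\ell=\lim|C|^{-1/N}\in[0,\infty]$.

Equation \eqref{YQ} expresses $Q(x)$ through $Q(x/q)$, and we iterate it until the argument leaves the unit disc. For $|x|\leq q$ we have $|S(x/q)|\leq\frac{4q}{(1+q)^2}|S(x)|$. Thus for every $\varrho<1$ close enough to $1$,
\begin{equation}\label{Qbound}
Q(1/x)=O\big(1+\varrho^N|C||S(x)|^N\big),\qquad Q(x)=O\big(1+\varrho^{-N}|C||S(x)|^N\big)
\end{equation}
on compact subsets of $0<|x|\leq1$. The iteration gives this away from the discrete set where it divides by a zero of $Y_\infty$. The maximum principle on small circles covers that set, at the cost of a slight change in $\varrho$.

By \eqref{YQ} and \eqref{Qbound}, $YQ/(CJ)\to H(qx)$ locally uniformly on
\[
D_{\rm in}:=\{|x|<1:\ |S(x)|>\ell\}.
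\]
By Hurwitz's theorem, $H(qx)/Y_\infty$ is analytic on $D_{\rm in}$, and
\begin{equation}\label{inner}
Q/(CJ)\to H(qx)/Y_\infty\quad\text{on }D_{\rm in}.
\end{equation}

On $(0,w_2]$, the zeros of $H(qx)$ are simple and of the form $1/(q^ka)$ with $k\geq1$. So by (i), $w_1\in D_{\rm in}$ implies $w_1=1/(qa)$. In that case $w_1$ already makes $Y_\infty$ vanish at all these points, and no zero of $H(qx)$ is left for $w_2$. Hence $w_2\notin D_{\rm in}$ in every case. We may therefore write $\ell=S(x_*)$ with $0\leq x_*\leq w_2$.

\medskip\noindent\emph{Step 3: the outer region.}
The connected set $D_{\rm out}:=\{x\in\mathbb C^*:|S(x)|<\ell\}$ contains the annulus $1/r\leq|x|\leq r$. By \eqref{Qbound}, we may assume that $Q\to Q_\infty$ on $D_{\rm out}$. The normalization gives $Q_\infty\neq0$.

The last term of \eqref{TQ} is exponentially small on compact subsets of $D_{\rm out}\cap\{|x|<q^{-1/2}\}$. This follows from \eqref{Qbound} at $qx$ and the smallness of $\eta$. If the limiting $q$ is $0$, we instead apply \eqref{Qbound} on a small circle around $0$ and use the maximum principle for $Q/J$. Hence
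\begin{equation}\label{outer}
g(x)Q(x)-h^*(x)Q(1/x)\quad\text{is exponentially small there}.
\end{equation}
Consequently $g$ is bounded on some circle of radius larger than $r$, so $\|g-g_\infty\|\to0$. Also $|g_\infty|=|h|$ on the unit circle.

It follows that $g_\infty/((x-a)(1-bx)(1-cx)(1-dx))$ is a ratio of finite Blaschke products. By \eqref{basic}, it equals $-1$ at $x=-1$. If $b\neq1$ it equals $1$ at $x=1$, so its winding number is odd. If $b=1$, then $g_\infty(1)=0$. Thus $g_\infty$ has three zeros in the open disc when $b<1$ and two when $b\geq1$. Setting $w_3:=b$ in the latter case, we get
\[
g_\infty=G_w,\qquad aw_1w_2w_3=g_\infty(0)=1 .
\]

Put $V(y)=(by)_\infty(cy)_\infty(dy)_\infty/\prod_{i=1}^3(w_iy)_\infty$. This has no zeros or poles in the closed unit disc. The function $Q_\infty(x)/(V(1/x)V(qx))$ is analytic on $1\leq|x|\leq1/q$. It is invariant under $x\mapsto1/(qx)$, and it is even by \eqref{outer}. It is therefore real on the boundary of this region, and hence constant. For $q=0$ the region includes $\infty$, and the same conclusion holds. So
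\begin{equation}\label{Qinf}
Q_\infty(x)=\text{const}\cdot V(1/x)V(qx)\quad\text{on }D_{\rm out}.
\end{equation}

In particular $V(1/x)$ has no pole in $(x_*,1)$. If $w_3>x_*$, this forces $w_3=b$, because $w_3>qb$. Then no factor is left to cancel a pole at $w_2$. Hence $w_2\leq x_*$ in every case. Together with Step 2, this gives
\begin{equation}\label{alt}
w_2=x_*,\qquad \big(w_1=x_*\ \text{ or }\ w_1=\tfrac1{qa}<x_*\big),\qquad \big(w_3=x_*\ \text{ or }\ w_3=b>x_*\big).
\end{equation}

\medskip\noindent\emph{Step 4: the zeros near $x_*$.}
By \eqref{Qbound} and \eqref{Qinf}, $Q(1/x)$ converges near $x_*$ to a multiple of $V(x)V(q/x)$. This limit does not vanish at $x_*$, because either $w_3=b$ or $x_*=w_3>qb$. Next, $qx_*\in D_{\rm in}$. The limit \eqref{inner} does not vanish there, because either $w_1=1/(qa)$ or $q^2ax_*<1$.

Therefore \eqref{TQ} shows that the zeros of $g$ near $x_*$ are, with multiplicity, among the roots of
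\begin{equation}\label{local}
b-x=c_N\,(1-qax)\,S(x)^NA_N(x).
\end{equation}
Here $c_N\neq0$ is real. The function $A_N$ is analytic and real on the real axis, satisfies $A_N(x_*)=1$, and converges on a fixed neighborhood of $x_*$. At a non-real zero we have $\im x=O(1/N)$, so \eqref{local} gives $\theta\in\pi\mathbb Z+O(1/N)$. This proves the second half of \eqref{claim}.

Suppose that $x_*\notin\{b,1/(qa)\}$, and put $j=\mathbf 1_{x_*>b}+\mathbf 1_{x_*<1/(qa)}$. Absorb the two linear factors of \eqref{local} into $c_N$ and $A_N$. The equation then says that $e^\zeta$ equals a real constant, where $\zeta=N\log S+\log A_N$ is a local coordinate at $x_*$. At our zeros in the lower half disc, $\theta=\im\zeta+(1-j)\pi+O(1/N)$. Hence $|\im\zeta|\leq j\pi$, and at most $j+1$ of the $w_i$ equal $x_*$. By \eqref{alt}, at most $2-j$ of them differ from $x_*$. Both bounds are thus attained, and
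\begin{equation}\label{form}
w=\big(\min(x_*,1/(qa)),\ x_*,\ \max(x_*,b)\big).
\end{equation}
Moreover, the zeros near $x_*$ share the same value of $\re\zeta$, and have
\begin{equation}\label{phases}
\im\zeta=-j\pi,\ -(j-2)\pi,\ \dots,\ j\pi .
\end{equation}

Suppose instead that $x_*\in\{b,1/(qa)\}$. By \eqref{alt}, either \eqref{form} holds or $w_1=w_2=w_3=a^{-1/3}$. In the latter case (ii) gives $G_w=\hat g$. Finally, \eqref{form} and $aw_1w_2w_3=1$ imply $x_*=\hat x$. So $g_\infty=\hat g$ in all cases, which proves \eqref{claim}.

\medskip\noindent\emph{Step 5: the expansion.}
At the given parameters, \eqref{claim} and \eqref{basic} yield $\lambda_N\to-\frac{1-q}2(\hat g/h)'(-1)=\lambda_\infty$.

Assume now that $\hat x\notin\{b,1/(qa)\}$. If $\hat x<b\leq1$, then $g(b)$ is exponentially small by \eqref{outer} and \eqref{Qinf}. If $1/(qa)<\hat x$, the last term of \eqref{TQ} vanishes at $1/(qa)$. Then $g(1/(qa))$ is exponentially small by \eqref{Qbound} and \eqref{inner}. So the corresponding simple zeros of $g$ converge exponentially fast.

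By \eqref{outer}, $\Lambda(x)\Lambda(1/x)-1$ is exponentially small near the unit circle. Write the $j+1$ zeros near $\hat x$ as $\hat xe^{u_k}$, and put $f(u)=1/(1+\hat xe^u)$. Up to exponentially small errors, Lemma \ref{PJ} for $\Lambda$ gives
\[
\sum_ku_k=0,\qquad \lambda_N-\lambda_\infty=(1-q)\sum_k\big(f(u_k)-f(0)\big).
\]
Since $d\log S/du=-(1-\hat x)/(1+\hat x)$ at $u=0$, equation \eqref{phases} gives $u_k=O(1/N)$ and
\[
\sum_ku_k^2=-\frac{2j^2\pi^2}{N^2}\Big(\frac{1+\hat x}{1-\hat x}\Big)^2+O(N^{-3}).
\]
The result follows from $f''(0)=-\hat x(1-\hat x)/(1+\hat x)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMC}]
\emph{Step 1: uniqueness.}
With $\vartheta=\arg\kappa^2\in(0,\pi)$, the first equation in \eqref{limit} describes the arc
\[
|\kappa|^2=\frac{(m+1)\pi-m\vartheta}{\sin\vartheta}>1 .
\]
Along this arc, $d\kappa/dv=-\frac12(\kappa+m/\kappa)^{-1}$ has negative real part. The integral in \eqref{limit} increases with $v$. So there is at most one solution.

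\medskip\noindent\emph{Step 2: the TASEP.}
Take $q=c=d=0$ and $(a,b)=(0,0)$, $(1,0)$ or $(1,1)$, for $m=1$, $0$ or $-1$ respectively. Then
\[
\Lambda(x)\Lambda(1/x)=1+B(2+s)^{N+1}(2-s)^m .
\]
By Theorem \ref{ThmT}, the only zeros in the disc are a principal pair, which we write as $\exp(-2\kappa_{1,2}/\sqrt N)$. Put $e^v=4^{N+1}(4/N)^mB$. At $x=e^{2iy/\sqrt N}$,
\[
L=\log\Big(1+e^v\cos^{2N+2}\big(y/\sqrt N\big)\big(N\sin^2(y/\sqrt N)\big)^m\Big),
\]
and Lemma \ref{PJ} gives
\begin{equation}\label{jensen}
4\pi\re(\kappa_1+\kappa_2)=\int_{|y|\leq\pi\sqrt N/2}L\,dy .
\end{equation}

For either zero, put $X=N(s-2)/4=N\sinh^2(\kappa/\sqrt N)$ and $\Delta=|N+X|-N$. Then
\begin{equation}\label{geom}
e^{-v}=(1+\Delta/N)^{N+1}|X|^m,\quad |X|+\Delta=N\big(\cosh(2\re\kappa/\sqrt N)-1\big),\quad |X|\leq|\Delta|+2\pi,
\end{equation}
where the inequality comes from \eqref{wedge}. We claim that $v$ stays bounded.

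If $v\to+\infty$ along a subsequence, then \eqref{jensen} gives $\re\kappa\to\infty$ for one zero. By \eqref{geom}, $\Delta\to+\infty$ and then $e^{-v}\to\infty$, a contradiction.

If $v\to-\infty$, then $|X|+\Delta\to0$ for both zeros, so $e^{-v}\leq|X|^me^{-|X|+o(1)}$. This requires $m=-1$ and $X\to0$ for both zeros. But both solve $X=e^v(1+X/N)^{N+1}$, which has only one root in $|X|<1$ by Rouch\'e's theorem. This proves the claim.

Now \eqref{jensen} bounds $|X|+\Delta$, and \eqref{geom} then bounds $X$. By the definition of a principal pair, a subsequential limit with $\im X\geq0$ satisfies
\[
X=\kappa^2,\qquad X+m\log X=-v+(m+1)\pi i .
\]
A real limit is possible only for $m=-1$ and $v\leq-1$, and then one of the two limits has $X\geq1$. This contradicts \eqref{jensen}, since $\int\log(1+e^vy^{-2})\,dy=2\pi e^{v/2}<4\pi$. So every limit solves \eqref{limit}. Hence a solution $(v_*,\kappa_*)$ exists, and $(v,\kappa)\to(v_*,\kappa_*)$. By the Poisson-Jensen formula, $\Lambda\to1$ on compact subsets of the disc.

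\medskip\noindent\emph{Step 3: general parameters.}
Join the point of Step 2 to the given parameters by a segment, along which $m$ is constant. Fix $r<1$ larger than the given $q$. Put $P=Y/H$, which is analytic in the open unit disc, and $\psi(x)=P(x)/P(qx)$. By \eqref{YY},
\begin{equation}\label{psi}
\psi(x)\psi(1/x)=1+B(2+s)^{N+1}(2-s)^m\,\frac{F(x)}{P(qx)P(q/x)} .
\end{equation}
Here $F$ is independent of $N$, continuous in the parameters, analytic near the unit circle and positive on it.

For a small $\epsilon>0$, call a point of the segment good if the following three conditions hold:
\begin{itemize}
\item $B>0$;
\item $|P-1|<1/2$ on $|x|\leq r$;
\item $P$ has exactly two zeros in the open disc, $\exp(-2\kappa/\sqrt N)$ and its conjugate, with $|\kappa-\kappa_*|<\epsilon$.
\end{itemize}
By Step 2, the starting point is good for large $N$. When $B>0$, equation \eqref{YY} shows that $Y$ (for $m=1$) or $Y/(1-x)$ (for $m\leq0$) has no zero on the unit circle. So the number of zeros in the disc is locally constant, and the good points form an open set. At a limit of good points, evaluating \eqref{psi} at the limiting zero shows that $B\neq0$. Thus all three conditions persist there, except that the bounds $1/2$ and $\epsilon$ may be attained.

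Take any sequence of such limit points with $N\to\infty$, and put $e^v=4^{N+1}(4/N)^mBF(1)$. Evaluating \eqref{psi} at a zero shows that $v$ is bounded. Hence $L=\log|\psi|^2\geq0$ has mean $O(N^{-1/2})$. Since $\psi(0)=1$ and both zeros tend to $1$, the Poisson-Jensen formula gives $\psi\to1$ on $|x|\leq r$. Therefore $P=\prod_{k\geq0}\psi(q^kx)\to1$ there.

Now \eqref{psi} at the zero and the first formula of Lemma \ref{PJ} show that every limit of $(v,\kappa)$ solves \eqref{limit}. The multiple of $\pi i$ is the correct one because $\epsilon$ is small. By Step 1, $\kappa\to\kappa_*$. So neither bound is attained for large $N$. The whole segment is therefore good, and $(v,\kappa)\to(v_*,\kappa_*)$ at its endpoint.

\medskip\noindent\emph{Step 4: the constant.}
By \eqref{defY}, $\Lambda=\psi+O((1+x)^{2N+1})$. So Lemma \ref{PJ} and \eqref{basic} give
\[
\frac{\re\kappa}{\sqrt N}=\frac{\langle L\rangle}8,\qquad \frac{\lambda_N}{1-q}=\re\tanh\frac{\kappa}{\sqrt N}-\frac18\Big\langle L\Big(1+\tan^2\frac y{\sqrt N}\Big)\Big\rangle .
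\]
The terms of order $N^{-1/2}$ cancel exactly, leaving
\[
\frac{\lambda_N}{1-q}=\re\Big(\tanh\frac\kappa{\sqrt N}-\frac\kappa{\sqrt N}\Big)-\frac1{8\pi\sqrt N}\int_{|y|\leq\pi\sqrt N/2}L\,\tan^2\frac y{\sqrt N}\,dy .
\]
Multiply by $N^{3/2}$. Since $\cos^{2N}(y/\sqrt N)\leq e^{-y^2}$ on this range, dominated convergence shows that the right side tends to $C_m$.
\end{proof}

\end{document}
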